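\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\mathbb{E}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\tm}{\tilde m}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Parisi measures and phase transitions in generic Sherrington-Kirkpatrick type models.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for almost every mixture of $p$-spin interactions, and for an arbitrary bounded prior distribution of the spins, the Parisi measure consists of finitely many atoms and finitely many intervals carrying a smooth density. This holds simultaneously at all temperatures and all external fields. For $\pm1$ spins we also prove that, outside a closed countable set of temperatures, the pattern of atoms and intervals is locally constant and the free energy is infinitely differentiable.
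\end{abstract}

\section{Introduction and main results.}

The Parisi formula expresses the free energy of a mean field spin glass as a minimum over probability measures. Its physical content lies in the minimizer. One atom means replica symmetry, $k+1$ atoms mean $k$ steps of replica symmetry breaking, and an interval in the support means full replica symmetry breaking. In physics it is taken for granted that only these patterns and their finite combinations occur, and that the phase diagram is made of regions in which one pattern persists. The formula itself does not visibly exclude infinitely many atoms, a Cantor set as support, or a whole interval of temperatures at which the free energy is not smooth. In this paper we exclude these possibilities for almost every model.

We work with the generalized Sherrington-Kirkpatrick (SK) model of Panchenko \cite{P05}. Let $\nu$ be a probability measure on a bounded set $\Sigma\subseteq\Reals$, not concentrated at one point, and let $[d,D]$ be the smallest interval that contains $\sigma^2$ with $\nu$-probability one. Let
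$$
\xi(x)=\sum_{p\geq2}c_px^p,\qquad c_p\geq0,\quad c_2>0,
$$
be an entire function. Let $H_N$ be the centered Gaussian process on $\Sigma^N$ with covariance $N\xi(N^{-1}\sum_i\sigma_i^1\sigma_i^2)$. For $\beta>0$ and $h\in\Reals$ the free energy is
$$
F_N=\frac1N\,\e\log\int_{\Sigma^N}\exp\Bigl(\beta H_N(\sigma)+h\sum_{i\leq N}\sigma_i\Bigr)d\nu^{N}(\sigma).
$$
Given $u\in(0,D]$, $\lambda\in\Reals$ and a probability measure $\mu$ on $[0,u]$, put
\begin{equation}
f(x)=\log\int_\Sigma\exp\bigl(\sigma(x+h)+\lambda\sigma^2\bigr)d\nu(\sigma).
\label{f}
\end{equation}
Let $\Psi$ solve $\partial_q\Psi+\frac12\beta^2\xi''(q)(\Psi_{xx}+\mu([0,q])\Psi_x^2)=0$ with $\Psi(u,x)=f(x)$, and define
\begin{equation}
\PP(\mu,\lambda,u)=\Psi(0,0)-\lambda u-\frac{\beta^2}2\int_0^u\mu([0,q])\,q\,\xi''(q)\,dq.
\label{P}
\end{equation}
It is proved in \cite{P05} that, for even $\xi$, $F_N$ converges to $\sup_{u\in[d,D]}\inf_{\lambda,\mu}\PP(\mu,\lambda,u)$. When $\nu$ is uniform on $\{-1,+1\}$ we have $u=1$ and $\lambda$ cancels. One then recovers the Parisi formula
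$$
F(\beta):=\lim_{N\to\infty}F_N=\min_\mu\PP(\mu,0,1),
$$
proved by Guerra \cite{G} and Talagrand \cite{T-P} for even $\xi$ and by Panchenko \cite{P14} in general.

For every $(\beta,h,u,\lambda)$ the functional (\ref{P}) has a unique minimizer $\mu$, which we call the {\it Parisi measure}. This covers in particular the optimal $u$ and $\lambda$. We say that $\mu$ is of {\it finite type} if
\begin{equation}
\mu=\sum_{i\leq n}a_i\delta_{q_i}+\sum_{j\leq n'}\rho_j(q)\,I(q\in I_j)\,dq,
\label{type}
\end{equation}
where $n,n'<\infty$, the $I_j$ are disjoint closed intervals, and each $\rho_j\in C^\infty(I_j)$ is positive except at finitely many points.

By a {\it random mixture} we mean that the $c_p\geq0$ are independent random variables, that $\xi$ is almost surely entire, and that $c_p$ has a density for every even $p$. The odd coefficients are arbitrary and may vanish. For example, one can start from any given model and add to each even coefficient an independent variable uniform on $[0,\eps/p!]$.

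\begin{theorem}\label{Th1}
Let $\nu$ be as above and let $\xi$ be a random mixture. With probability one, the Parisi measure is of finite type for all $\beta>0$, $h\in\Reals$, $u\in(0,D]$ and $\lambda\in\Reals$.
\end{theorem}

No temperature is excluded here, not even a critical one. The second result describes the dependence on the temperature.

\begin{theorem}\label{Th2}
Let $\nu$ be uniform on $\{-1,+1\}$, let $h\in\Reals$ and let $\xi$ be a random mixture. With probability one there is a closed countable set $S\subseteq(0,\infty)$ such that, on each connected component of $(0,\infty)\setminus S$:
\begin{enumerate}
\item[(a)] the number and the order of the isolated atoms and of the intervals in (\ref{type}) do not depend on $\beta$;
\item[(b)] each $\rho_j$ is strictly positive on $I_j$, and each nonzero endpoint of $I_j$ is an atom;
\item[(c)] the free energy $F(\beta)$ and the positions and masses of the atoms are $C^\infty$ functions of $\beta$.
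\end{enumerate}
\end{theorem}

The study of Parisi measures was begun by Talagrand \cite{T-PM}. Convexity of the functional, discussed as a conjecture in \cite{P05}, was proved by Auffinger and Chen \cite{AC2}, and the optimality conditions were found by Chen \cite{C} and by Jagannath and Tobasco \cite{JT2}. Auffinger and Chen \cite{AC1} proved that the measure has a smooth density inside any interval contained in its support, but this says nothing about the remaining part of the support. For spherical models the functional is explicit and the number of components can be bounded \cite{JT3}.

For $\pm1$ spins the support has recently been determined in special cases: by Lopatto for the SK model \cite{L1} (see also \cite{L2}), and by Zhou for the pure $p$-spin models \cite{Z}. Aronow and Lopatto \cite{AL} treat replica symmetry breaking of arbitrary depth. For general mixtures at low temperature, we know of no earlier result that bounds the number of components of the support, or that gives smoothness of $F$ beyond the differentiability of \cite{T-PM,P08}. Theorem \ref{Th2} is similar in spirit to the generic regularity of equilibrium measures in random matrix theory, due to Kuijlaars and McLaughlin \cite{KM}.

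Two questions remain open. Our theorems do not decide whether a prescribed $\xi$ belongs to the exceptional set, which may well be empty in Theorem \ref{Th1}. Also, we prove that $S$ is closed and countable, not that it is locally finite.

The proofs view the Parisi formula as an obstacle problem of fourth order. Infinitely many components force a contact of infinite order with the obstacle, which imposes infinitely many equations on the derivatives of $\xi$ at one point. One would like to destroy these equations by perturbing $\xi$, as in Thom's transversality theorem. The difficulty is that the unknown Parisi measure enters the equations and responds to the perturbation. We show that this response is controlled by two derivatives of the perturbation. Polynomials of high degree can therefore change the higher derivatives of $\xi$ at a point while hardly moving the Parisi measure.

{\bf Organization of the paper.} In Section \ref{SecFun} we prove a quantitative convexity of the Parisi functional and deduce the stability of its minimizer. In Section \ref{SecContact} we show that the Parisi measure is of finite type unless there is a contact of infinite order. Such contacts are removed in Section \ref{SecFlat}, which proves Theorem \ref{Th1}. In Section \ref{SecIFT} we show that nondegenerate minimizers depend smoothly on $\beta$. In Section \ref{SecCount} we count the degenerate temperatures and prove Theorem \ref{Th2}.

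\section{Parisi functional.}\label{SecFun}

We first change the time variable. Put
\begin{equation}
T=\beta^2\xi'(u),\qquad q(t)=(\xi')^{-1}\bigl(t\xi'(u)\bigr),\qquad \kappa(t)=Tq(t),\qquad 0\leq t\leq1.
\label{kappa}
\end{equation}
The map $q$ is a smooth diffeomorphism of $[0,1]$ onto $[0,u]$. We use it to regard $\mu$ as a measure on $[0,1]$, and write $m(t)=\mu([0,t])$. Let $\MM$ be the set of such distribution functions. Up to the constant $-\lambda u$, the functional (\ref{P}) becomes
\begin{equation}
\PP(m)=\Phi(0,0)-\frac12\int_0^1m\kappa\,dt,
\label{Pm}
\end{equation}
where
$$
\partial_t\Phi+\frac T2\bigl(\Phi_{xx}+m\Phi_x^2\bigr)=0,\qquad\Phi(1,x)=f(x).
$$
The first term of (\ref{Pm}) depends on the model only through $\omega=(T,h,\lambda)$. In this section $\kappa$ may be any $C^2$ function with $\kappa(0)=0$. Constants $C,c>0$ are uniform over $m\in\MM$ and over $\omega$ in a compact set on which $T>0$.

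We have $f''>0$, and all derivatives of $f$ of positive order are bounded. As in \cite{AC2,JT1}, $\Phi$ is well defined for any bounded $m$, and its $x$-derivatives of positive order are bounded and Lipschitz in $t$. Indeed, the maximum principle bounds $\Phi_x$, Duhamel's formula then bounds $\Phi_{xx}$, and the higher derivatives solve linear equations. We will also use the following standard estimate. If $b$ is bounded together with its $x$-derivatives and $\partial_tw+\frac T2w_{xx}+bw_x=r$, then
\begin{equation}
\|w(t)\|_{C^k}\leq C_k\Bigl(\|w(1)\|_{C^k}+\int_t^1\|r(s)\|_{C^k}\,ds\Bigr).
\label{lin}
\end{equation}

Let $W$ be a Brownian motion and define
$$
dX=Tm\Phi_x(t,X)\,dt+\sqrt T\,dW,\quad X_0=0,\qquad \phi_j(t)=T^{j/2}\partial_x^j\Phi(t,X_t).
$$
By It\^o's formula, for $j\geq1$,
\begin{equation}
d\phi_j=\phi_{j+1}\,dW-\frac m2\sum_{i=1}^{j-1}\binom ji\phi_{i+1}\phi_{j-i+1}\,dt.
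\label{ito}
\end{equation}
Thus $\phi_1$ is a martingale and $\phi_2$ is a supermartingale. It follows that $\phi_2>0$ and $\e\phi_2(t)\geq T\e f''(X_1)\geq c$. Put
\begin{equation}
\Gamma(t)=\e\phi_1(t)^2,\quad y_0=\Gamma-\kappa,\quad g(t)=\int_t^1y_0-\min_{s\in[0,1]}\int_s^1y_0,\quad Z=\{g=0\}.
\label{g}
\end{equation}
We call $Z$ the {\it contact set}.

When two sets of data are compared, objects attached to the second carry a tilde, and we write $\delta m=\tm-m$, $\delta\kappa=\tilde\kappa-\kappa$, and so on. The basic quantity is
$$
\Delta(t)=\int_t^1\delta m(s)\,ds.
$$
We put $\Delta_0=0$ if both $f$ and $\tilde f$ are even, and $\Delta_0=|\Delta(0)|$ otherwise.

The first lemma is a quantitative form of the argument of \cite{AC2}. Its last assertion is the optimality condition of \cite{C,JT2}.

\begin{lemma}\label{Lconv}
For fixed $\omega,\kappa$ and any $m,\tm\in\MM$,
\begin{equation}
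\PP(\tm)-\PP(m)\geq\frac12\int_0^1\delta m\;y_0\,dt+c\|\Delta\|_2^2.
\label{conv}
\end{equation}
The functional $\PP$ has a unique minimizer, and $m$ is the minimizer if and only if $\mu(Z)=1$.
\end{lemma}
{\bf Proof.} For any bounded adapted process $\zeta$, It\^o's formula gives
$$
\tilde\Phi(0,0)\geq\e f\Bigl(\sqrt T\Bigl(\int_0^1\tm\zeta\,dt+W_1\Bigr)\Bigr)-\frac12\e\int_0^1\tm\zeta^2\,dt,
$$
with equality if $\tm=m$ and $\zeta=\phi_1$. Take $\zeta=\phi_1$. The argument of $f$ is then $X_1+\sqrt TV$, where
$$
V=\int_0^1\delta m\,\phi_1\,dt=\Delta(0)\phi_1(0)+\int_0^1\Delta\,\phi_2\,dW.
$$
We have $\sqrt T\,\e f'(X_1)V=\e\phi_1(1)V=\int\delta m\,\Gamma$. Since $V$ is bounded and $f''>0$, Taylor's formula shows that for each $R$ there is $c_R>0$ such that
$$
\tilde\Phi(0,0)-\Phi(0,0)\geq\frac12\int\delta m\,\Gamma+c_R\,\e V^2I(|X_1|\leq R).
$$
Let $n^2=\Delta(0)^2\phi_1(0)^2+\|\Delta\|_2^2$. Since $\phi_2$ is bounded and $\e\phi_2^2\geq c$, we have $\e V^2\geq cn^2$ and $\e V^4\leq Cn^4$. By the Cauchy-Schwarz inequality, $\e V^2I(|X_1|>R)\leq cn^2/2$ for large $R$. This proves (\ref{conv}).

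The difference $w=\tilde\Phi-\Phi$ solves
\begin{equation}
(\partial_t+\mathcal L)w=-\frac T2\,\delta m\,\Phi_x^2,\qquad \mathcal L=\frac T2\Bigl(\partial_x^2+\tm(\Phi_x+\tilde\Phi_x)\partial_x\Bigr),
\label{w}
\end{equation}
with $w(1,\cdot)=0$. By (\ref{lin}), $\PP$ is continuous in the $L^1$ norm, so it attains its minimum on $\MM$. By (\ref{w}) and the Feynman-Kac formula, the derivative of $\PP(m+\eps\,\delta m)$ at $\eps=0$ equals
$$
\frac12\int\delta m\;y_0\,dt=\frac12\int g\,d(\tilde\mu-\mu).
$$
This is nonnegative for all $\tilde\mu$ if and only if $\mu(Z)=1$. Together with (\ref{conv}), this finishes the proof.
\qed

\begin{lemma}\label{Lpert}
Let $Q$ be a polynomial in $\phi=(\phi_1,\phi_2,\ldots)$. For any $(m,\omega)$, $(\tm,\tilde\omega)$ and $t\in[0,1]$,
$$
\bigl|\e Q(\tilde\phi(t))-\e Q(\phi(t))\bigr|\leq C_Q\bigl(|\Delta(t)|+\Delta_0+\|\Delta\|_2+|\delta\omega|\bigr).
$$
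\end{lemma}
{\bf Proof.} For fixed $m$, the dependence on $\omega$ is Lipschitz by (\ref{lin}). So let $\tilde\omega=\omega$. Since $\Delta'=-\delta m$, equation (\ref{w}) gives
$$
(\partial_t+\mathcal L)\Bigl(w-\frac T2\Delta\,\Phi_x^2\Bigr)=-\frac T2\,\Delta\,(\partial_t+\mathcal L)\Phi_x^2.
$$
The right hand side is $O(|\Delta(t)|)$ in every $C^k$ norm. By (\ref{lin}),
\begin{equation}
\|w(t)\|_{C^k}\leq C_k\bigl(|\Delta(t)|+\|\Delta\|_2\bigr).
\label{wk}
\end{equation}
It remains to compare $\e\chi(\tilde X_t)$ with $\e\chi(X_t)$, where $\chi$ is bounded with all its derivatives. Let $\psi(s,x)=\e(\chi(X_t)\,|\,X_s=x)$. By It\^o's formula the difference equals
$$
T\int_0^t\e\Bigl[\bigl(\delta m\,\Phi_x+\tm\,w_x\bigr)\psi_x\Bigr](s,\tilde X_s)\,ds.
$$
The term with $w_x$ is $O(\|\Delta\|_2)$ by (\ref{wk}). The function $s\mapsto\e[\Phi_x\psi_x](s,\tilde X_s)$ is Lipschitz. Integrating by parts, we bound the other term by
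$$
C\bigl(|\Delta(t)|+|\Delta(0)\Phi_x(0,0)|+\|\Delta\|_2\bigr).
$$
Finally, $\Phi_x(0,0)=0$ when $f$ is even.
\qed

\begin{lemma}\label{Lstab}
If $m$ and $\tm$ are the minimizers for $(\omega,\kappa)$ and $(\tilde\omega,\tilde\kappa)$, then
\begin{equation}
c\|\Delta\|_2^2\leq\int_0^1\delta m\;\delta\kappa\,dt+C|\delta\omega|\bigl(\|\Delta\|_2+\Delta_0\bigr).
\label{stab1}
\end{equation}
In particular,
\begin{equation}
\|\Delta\|_2\leq C\bigl(\|\delta\kappa'\|_2+|\delta\omega|+\Delta_0\bigr).
\label{stab2}
\end{equation}
The term $\Delta_0$ in (\ref{stab2}) can be omitted if $\delta\omega=0$, or if $\Delta_0$ is bounded by a constant multiple of $\|\Delta\|_2$.
\end{lemma}
{\bf Proof.} Let $\hat\Gamma$ correspond to $(\tm,\omega)$. Adding (\ref{conv}) to the same inequality with $m$ and $\tm$ exchanged, we get $c\|\Delta\|_2^2\leq\int\delta m\,(\hat\Gamma-\Gamma)$. Optimality of $m$ and $\tm$ gives $\int\delta m\,(\tilde\Gamma-\Gamma)\leq\int\delta m\,\delta\kappa$.

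Put $e=\hat\Gamma-\tilde\Gamma$. Since $\Gamma'=\e\phi_2^2$, Lemma \ref{Lpert} gives $|e|+|e'|\leq C|\delta\omega|$. Moreover $e(0)=0$ if $f$ and $\tilde f$ are even. Now (\ref{stab1}) follows from $\int\delta m\;e=\Delta(0)e(0)+\int\Delta e'$. In the same way $\int\delta m\,\delta\kappa=\int\Delta\,\delta\kappa'$, which gives the remaining assertions.
\qed

\section{The contact set.}\label{SecContact}

In this section $\kappa$ is smooth and $m$ is the minimizer. By (\ref{ito}), for every polynomial $Q$ the drift of $Q(\phi)$ is $(\DD_{m(t)}Q)(\phi)$, where $\DD_\alpha$ is a differential operator that depends affinely on the number $\alpha$. Define $Q_0^\alpha=\phi_1^2$ and $Q^\alpha_{k+1}=\DD_\alpha Q^\alpha_k$. Thus
$$
Q_1^\alpha=\phi_2^2,\qquad Q_2^\alpha=\phi_3^2-2\alpha\phi_2^3,\qquad Q_3^\alpha=\phi_4^2-12\alpha\phi_2\phi_3^2+6\alpha^2\phi_2^4.
$$
These first polynomials are familiar, see for example \cite{AC1,ACZ}. We need the whole sequence. Put
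$$
Y_k(t,\alpha)=\e Q_k^\alpha(\phi(t))-\kappa^{(k)}(t),\qquad y_k(t)=Y_k(t,m(t)).
$$
Each $Y_k$ is a polynomial in $\alpha$ with Lipschitz coefficients, and for almost every $t$,
\begin{equation}
\partial_tY_k(t,\alpha)=Y_{k+1}(t,\alpha)+O(|m(t)-\alpha|).
\label{Yk}
\end{equation}
We have $y_2=A-mB$, where $A=\e\phi_3^2-\kappa''$ and $B=2\e\phi_2^3\geq c$. Therefore
\begin{equation}
g'=-y_0,\qquad g''=-y_1,\qquad g'''=-y_2,\qquad dg'''=B\,d\mu-y_3\,dt\quad\mbox{on }(0,1).
\label{beam}
\end{equation}
Together with $g\geq0$ and $\int g\,d\mu=0$, this is an obstacle problem of fourth order.

{\bf Definition.} A pair $(t_0,\alpha)\in[0,1]^2$ is a {\it flat point} if $Y_k(t_0,\alpha)=0$ for all $k\geq0$.

We call the components of $[0,1]\setminus Z$ {\it gaps}, and the components of $Z$ of positive length {\it contact intervals}. On a gap $m$ is constant. On a contact interval $y_0=y_1=y_2=0$, so that
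\begin{equation}
m=A/B,\qquad m'=y_3/B.
\label{mAB}
\end{equation}
If $m$ is $C^k$ on an interval then $A$ and $B$ are $C^{k+1}$ there. Hence $m$ is smooth on a contact interval, up to its endpoints.

By a {\it stretch} we mean a contact interval or the closure of a gap. On a stretch we always define $m$ and $y_k$ at the endpoints by continuity from the inside. These functions are then smooth, with bounds that do not depend on the stretch, and
\begin{equation}
y_k'=y_{k+1}+\partial_\alpha Y_k(t,m(t))\,m'.
\label{yk}
\end{equation}

\begin{proposition}\label{Pflat}
If there is no flat point, then $Z$ has finitely many components and $\mu$ is of finite type.
\end{proposition}
{\bf Proof.} Suppose that $Z$ has infinitely many components. Then there are gaps $(a,b)$ with both endpoints in $Z\cap(0,1)$ that converge to a point $t_0$ from one side. We may assume that they converge from the right, since a reflection does not affect the argument. Let $\alpha=m(t_0+)$. We will show that $(t_0,\alpha)$ is flat. To simplify notation, shift time so that $t_0=0$, and note that $g(0)=0$.

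Suppose that $k$ is the first index for which $\gamma:=Y_k(0,\alpha)/(k-3)_+!\neq0$. If $k\leq2$, then $y_0$ has a strict sign on some interval $(0,\eps)$. This is impossible, because $y_0=-g'$ vanishes at $a$ and $b$. So $k\geq3$, and
\begin{equation}
g(0)=g'(0)=g''(0)=g'''(0+)=0.
\label{zero}
\end{equation}
Let $M=\mu((0,b))$. Integrating (\ref{Yk}) $k-3$ times we get, uniformly on $(0,b)$ as $b\to0$,
\begin{equation}
y_3(t)=\gamma t^{k-3}+o(b^{k-3})+O(M).
\label{y3}
\end{equation}
Since $g$ has double zeros at $a$ and $b$, Rolle's theorem gives $t_*\in(a,b)$ with $g'''(t_*)=0$. The gap carries no mass, so (\ref{beam}) and (\ref{zero}) give
$$
cM\leq\int_{(0,t_*]}B\,d\mu=\int_0^{t_*}y_3\,dt\leq Cb^{k-2}+CbM.
$$
Hence $M=O(b^{k-2})$, and the last term in (\ref{y3}) can be dropped.

If $\gamma>0$, we integrate by parts four times on the gap:
$$
24\int_a^bg\,dt=-\int_a^b(t-a)^2(b-t)^2y_3(t)\,dt.
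$$
At least half of the weight $(t-a)^2(b-t)^2$ lies in $\{t\geq b/2\}$. By (\ref{y3}) the right hand side is negative for small $b$, contradicting $g\geq0$.

If $\gamma<0$, then (\ref{beam}), (\ref{zero}) and (\ref{y3}) give, for small $b$,
$$
6g(b)=\int_{(0,b)}(b-t)^3\,dg'''\geq-\int_0^b(b-t)^3y_3(t)\,dt>0,
$$
contradicting $b\in Z$. This proves that $Z$ has finitely many components.

The measure $\mu$ is carried by $Z$ and has a smooth density $m'$ inside each contact interval. If $m'$ had infinitely many zeros on such an interval, it would vanish to infinite order at some point $t_0$. By (\ref{mAB}), (\ref{yk}) and induction on $k$, so would every $y_k$. Then $(t_0,m(t_0))$ would be flat.
\qed

For later use we note one more consequence of (\ref{beam}).

\begin{lemma}\label{Lend}
Suppose that $Z$ has finitely many components, and let $t_0\in(0,1)$ be an endpoint of a contact interval. If $t_0$ is not an atom of $\mu$, then $y_3(t_0)=0$.
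\end{lemma}
{\bf Proof.} In this case $y_3$ is continuous at $t_0$, and $g=g'=g''=g'''=0$ at $t_0$. By (\ref{mAB}), $y_3(t_0)\geq0$. If $y_3(t_0)>0$, then $g''''<0$ near $t_0$ in the adjacent gap, so $g$ takes negative values.
\qed

\section{Removing the flat points.}\label{SecFlat}

From now on $\kappa$ is given by (\ref{kappa}). We let $\xi$ range over the Polish space of functions in $C^\infty([0,D])$ with $\xi(0)=\xi'(0)=0$ and $\xi''>0$. By Lemmas \ref{Lpert} and \ref{Lstab}, the minimizer and the functions $g$ and $Y_k$ depend continuously on all the parameters. The sets of mixtures considered below are therefore defined by Borel conditions and projections, and are universally measurable.

A {\it direction} is an even polynomial $v$ with $v(0)=0$. Since the even coefficients of a random mixture are independent and have densities, Fubini's theorem gives the following principle.

\medskip\noindent
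{\bf (F)} {\it Let $\mathcal V$ be a finite dimensional space of directions. If a measurable set of mixtures meets every translate of $\mathcal V$ in a Lebesgue null set, then it has probability zero.}
\medskip

Denote by a dot the derivative along $\xi+\eps v$ at $\eps=0$. From (\ref{kappa}),
\begin{equation}
\dot T=\beta^2v'(u),\qquad \dot\kappa(t)=\dot Tq(t)+T\,\frac{tv'(u)-v'(q(t))}{\xi''(q(t))}.
\label{dot}
\end{equation}
We write $H^j$ for the Sobolev space on $[0,1]$.

\begin{lemma}\label{Ldir}
Fix $\xi,\beta,u$, a point $t_0\in[0,1]$ and integers $1\leq j\leq n$, with $j$ odd if $t_0=0$. There is a sequence of directions along which $\dot T\to0$ and $\|\dot\kappa\|_{H^j}\to0$, while $(\dot\kappa^{(i)}(t_0))_{1\leq i\leq n}$ converges to a vector whose first nonzero entry has index $j$.
\end{lemma}
{\bf Proof.} Let $q_0=q(t_0)$, and let $\chi$ be a smooth even function with compact support that equals $1$ near $0$. On $[0,u]$ put
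$$
v'(q)=(q-q_0)^j\,\chi\bigl((q-q_0)/r\bigr).
$$
For small $r$ this function vanishes at $u$ and extends to a smooth odd function on $[-u,u]$. Its $H^j$ norm is $O(\sqrt r)$, and its derivatives at $q_0$ do not depend on $r$. By (\ref{dot}), $\dot T=0$ and $\dot\kappa=-Tv'(q)/\xi''(q)$ has the required properties as $r\to0$. It remains to approximate $v'$ in $C^n$ by odd polynomials.
\qed

\begin{proposition}\label{Pgen}
For a random mixture, with probability one there is no flat point for any $(\beta,u,h,\lambda)$.
\end{proposition}
{\bf Proof.} Let $\mathcal B$ be the closed set of all $(\xi,\beta,u,h,\lambda,t_0,\alpha)$ such that $(t_0,\alpha)$ is a flat point of the corresponding minimizer. To an element of $\mathcal B$ we attach the vector
$$
\pi=\Bigl(\beta,\,u,\,h,\,\lambda,\,t_0,\,\alpha,\,\int_{t_0}^1m,\,\int_0^1m\Bigr)\in\Reals^8.
$$
Fix a base point in $\mathcal B$, and let $\eta>0$ be small. Apply Lemma \ref{Ldir} at the base point with $n=19$ and the nine values $j\in K=\{3,5,\ldots,19\}$. We obtain directions $(v_j)_{j\in K}$ such that
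$$
|\dot T_j|+\|\dot\kappa_j\|_{H^1}\leq\eta
$$
and such that the matrix $(\dot\kappa_j^{(i)}(t_0))_{i,j\in K}$ is close to a fixed invertible triangular matrix. In particular, its inverse is bounded independently of $\eta$. Below, $C$ and $c$ depend only on the base point, while $C_v$ may also depend on the $v_j$.

Let $U$ be a small neighborhood of the base point, chosen after the $v_j$. Consider two elements of $\mathcal B\cap U$ with $\tilde\xi-\xi=\sum_j\eps_jv_j$. By Taylor's formula,
\begin{eqnarray}
|\delta\omega|+\|\delta\kappa\|_{H^1}&\leq&C\eta|\eps|+C_v|\delta\pi|,\label{low}\\
\max_{i\in K}\bigl|\tilde\kappa^{(i)}(\tilde t_0)-\kappa^{(i)}(t_0)\bigr|&\geq&c|\eps|-C_v|\delta\pi|.\label{high}
\end{eqnarray}
The last two coordinates of $\pi$ were chosen so that $|\Delta(t_0)|+\Delta_0\leq C|\delta\pi|$. By (\ref{stab2}) and (\ref{low}),
$$
\|\Delta\|_2\leq C\eta|\eps|+C_v|\delta\pi|.
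$$
Both points are flat, so
$$
\tilde\kappa^{(i)}(\tilde t_0)-\kappa^{(i)}(t_0)=\e Q_i^{\tilde\alpha}(\tilde\phi(\tilde t_0))-\e Q_i^\alpha(\phi(t_0)).
$$
By Lemma \ref{Lpert} and the Lipschitz dependence on $t$ and $\alpha$, the right hand side is at most $C\eta|\eps|+C_v|\delta\pi|$ in absolute value. If $\eta$ is small enough, comparison with (\ref{high}) yields
$$
|\eps|\leq C_v|\delta\pi|.
$$

Thus, on every translate of the nine dimensional space spanned by the $v_j$, the mixtures that occur in $\mathcal B\cap U$ form a Lipschitz image of a subset of $\Reals^8$. This is a Lebesgue null set, so by (F) these mixtures have probability zero. Countably many such neighborhoods cover $\mathcal B$.
\qed

{\bf Proof of Theorem \ref{Th1}.} Combine Propositions \ref{Pflat} and \ref{Pgen}. The change of variable $t\mapsto q(t)$ preserves the form (\ref{type}).
\qed

\section{Nondegenerate minimizers.}\label{SecIFT}

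In the rest of the paper $\nu$ is uniform on $\{-1,+1\}$, $u=1$, $\lambda=0$ and $h$ is fixed. Then $f(x)=\log\cosh(x+h)$ and $|\delta\omega|=|\delta T|$.

We first look at the endpoints of $[0,1]$. Since $|f'|<1$, we have $y_0(1)<0$, and so $1\notin Z$. If $h\neq0$, then $\Phi(0,\cdot)$ is strictly convex and symmetric about $-h$. Hence $y_0(0)=\phi_1(0)^2>0$ and $0\notin Z$. If $h=0$, then $y_0(0)=0$ for every $m$, and by \cite[Theorem 1]{AC1} the origin belongs to the support of the Parisi measure.

{\bf Definition.} The minimizer is {\it nondegenerate} if $Z$ has finitely many components, every isolated point of $Z$ is an atom of $\mu$ at which $y_1<0$, and $y_3>0$ on every contact interval.

For a nondegenerate minimizer, $Z$ is the support of $\mu$. Statement (b) of Theorem \ref{Th2} then holds by (\ref{mAB}) and Lemma \ref{Lend}.

\begin{proposition}\label{Pift}
Fix $\xi$ and suppose that the minimizer is nondegenerate at $\beta_0$. Then it is nondegenerate for all $\beta$ near $\beta_0$, and statements (a) and (c) of Theorem \ref{Th2} hold near $\beta_0$.
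\end{proposition}
{\bf Proof.} Let $t_1<\cdots<t_r$ be the boundary points of $Z$ in $(0,1)$ at $\beta_0$. All of them are atoms. They cut $[0,1]$ into stretches. Call a gap {\it inner} if both its endpoints are in $Z$. On the remaining gaps $m$ equals $0$ or $1$.

{\it Step 1. The equations.} We describe a function $m_w$ with the same pattern of stretches by a vector $w$, which consists of:
\begin{itemize}
\item the positions of the points $t_i$;
\item the constant value of $m_w$ on each inner gap;
\item the restriction of $m_w$ to each contact interval, rescaled affinely to an element of $C^1([0,1])$.
\end{itemize}
Let $w_0$ describe the minimizer at $\beta_0$. For $(w,\beta)$ near $(w_0,\beta_0)$, compute the $y_k$ from $m_w$, and let $\Xi(w,\beta)$ consist of:
\begin{itemize}
\item $y_0$ at each isolated atom other than $0$;
\item $y_1$ at the left endpoint of each contact interval, and also $y_0$ there unless this endpoint is $0$;
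\item the integral of $y_0$ over each inner gap;
\item the rescaled restriction of $y_2$ to each contact interval.
\end{itemize}
The numbers of scalar unknowns and scalar equations agree. So $\Xi(\cdot,\beta)$ maps a neighborhood of $w_0$ in a Banach space into the same space, and $\Xi(w_0,\beta_0)=0$.

After every stretch is rescaled to a fixed length, the points $t_i$ and $\beta$ enter the equation for $\Phi$ only through a piecewise constant diffusion coefficient. The derivatives of all orders of $\Phi$, and of the expectations $\e Q(\phi)$, with respect to this coefficient and to $m_w$ solve linear equations to which (\ref{lin}) applies. Moreover, the time derivative of $\e Q(\phi)$ is $\e(\DD_{m_w}Q)(\phi)$. It follows that $A$ and $B$ are $C^\infty$ functions of $(w,\beta)$ with values in $C^2$ on each contact interval. Hence $\Xi$ is $C^\infty$. Since $y_2=A-m_wB$, the derivative $\partial_w\Xi(w_0,\beta_0)$ acts on the function components as multiplication by $-B$, up to a compact operator. It is therefore Fredholm of index zero.

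{\it Step 2. Approximate solutions are exact minimizers.} For $w$ near $w_0$, the function $m_w$ is nondecreasing and at most $1$. Assume that $m_w(0)\geq0$, so that $m_w\in\MM$. Choose $\varrho\in C^2([0,1])$ with $\varrho(0)=0$ that agrees with $y_0$ on the contact intervals and at the isolated atoms, and has the same integral as $y_0$ over each inner gap. This can be done with
$$
\|\varrho\|_{C^2}\leq C\|\Xi(w,\beta)\|.
$$
We claim that $m_w$ is the minimizer for $\kappa+\varrho$.

Let $g_w$ be the primitive of $\varrho-y_0$ that vanishes at the top of the support of $m_w$. By the choice of $\varrho$, it vanishes with its first derivative on the whole support. On each rescaled gap it is close in $C^3$ to the function $g$ at $\beta_0$. At an isolated atom, $g''>0$. At an endpoint of a contact interval, $g_w''=0$, while the limit of $g'''$ from the gap is nonzero by (\ref{beam}), because the endpoint is an atom. Elsewhere in the gaps $g>0$. Therefore $g_w>0$ off the support, and the claim follows from Lemma \ref{Lconv}.

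The condition $m_w(0)\geq0$ is automatic unless a contact interval starts at $0$ and $m_{w_0}(0)=0$. In that case $h=0$ and $\phi_3(0)=0$, so that
$$
y_2(0)=-2m_w(0)\phi_2(0)^3-\kappa''(0).
$$
Hence $\kappa''(0)=0$ at $\beta_0$, and so for all $\beta$, because $\kappa$ is proportional to $\beta^2$. It follows that $m_w(0)=0$ at every zero of $\Xi$, and also along every direction in the kernel of $\partial_w\Xi(w_0,\beta_0)$.

{\it Step 3. Invertibility.} Let $\dot w$ belong to this kernel and put $w=w_0+\eps\dot w$. Then $\Xi(w,\beta_0)=O(\eps^2)$. By Step 2 and (\ref{stab2}), the function $\Delta$ that compares $m_w$ with $m_{w_0}$ satisfies $\|\Delta\|_2=O(\eps^2)$. On the other hand, away from the $t_i$,
$$
\lim_{\eps\to0}\frac{\Delta(t)}{\eps}=\int_t^1\dot m\,ds-\sum_{t_i>t}\mu(\{t_i\})\,\dot t_i,
$$
where $\dot m$ is the bounded function obtained by differentiating $m_w$ at a fixed time. The right hand side must vanish. Its jumps give $\dot t_i=0$ for all $i$, and then $\dot m=0$. Thus $\dot w=0$, and $\partial_w\Xi(w_0,\beta_0)$ is invertible.

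The implicit function theorem now gives a $C^\infty$ curve $w(\beta)$ of zeros of $\Xi$. By Step 2 with $\varrho=0$, each $m_{w(\beta)}$ is the minimizer at $\beta$ and is nondegenerate, with the same pattern as at $\beta_0$. Finally, $F(\beta)=\PP(m_{w(\beta)})$ is smooth by Step 1.
\qed

\section{Counting the phase transitions.}\label{SecCount}

Let $S$ be the set of $\beta>0$ at which the minimizer is degenerate. By Proposition \ref{Pift}, $S$ is closed in $(0,\infty)$ and (a), (b), (c) hold on its complement. It remains to prove that $S$ is almost surely countable.

By Proposition \ref{Pgen} we may assume that there are no flat points. Then $Z$ has finitely many components, and every degenerate minimizer has a point $t_0$ of one of the following kinds. To each kind except the first we attach a stretch $J\ni t_0$ and an integer $j$.
\begin{enumerate}
\item[(I)] $t_0\in(0,1)$ is an isolated point of $Z$ and is not an atom.
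\item[(II)] $t_0$ is an isolated atom and $y_1(t_0)=0$. Here $J$ is the closure of the gap to its right, and $j=1$.
\item[(III)] $t_0$ is an endpoint of a contact interval $J$ on which $y_3(t_0)=0$, and $t_0$ is either $0$ or an atom. Here $j=3$.
\item[(IV)] $t_0\in(0,1)$ belongs to a contact interval, is not an atom, and $y_3(t_0)=0$. Let $j+2\geq4$ be the first index $k$ with $y_k(t_0)\neq0$. If $t_0$ is an endpoint, $J$ is the closure of the adjacent gap. If $t_0$ is an interior point, $J$ is the contact interval.
\end{enumerate}
In the interior case of (IV), $y_3\geq0$ has a minimum at $t_0$. Hence $y_4(t_0)=0$ by (\ref{yk}), and $j\geq3$. So in all cases $j\geq3$ when $J$ is a contact interval, and $j$ is odd when $t_0=0$.

We sort the triples $(\xi,\beta,t_0)$ as above into countably many {\it classes}. Within a class we fix the kind, the integer $j$, the position of $t_0$ in $J$ (left end, right end or interior), and whether $t_0=0$. We also fix an integer $n$ such that all stretches have length at least $1/n$ and all atoms have mass at least $1/n$. For kind (IV) we require in addition that $|y_{j+2}(t_0)|\geq1/n$ and, in the interior case, that $t_0$ is at distance at least $1/n$ from the ends of $J$.

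\begin{lemma}\label{Lclass}
Every element of a class has a neighborhood $U$ and a direction $v\neq0$ with the following property. If two elements of the class lie in $U$ and $\tilde\xi-\xi=\eps v$, then $|\eps|\leq C_v|\delta\beta|$.
\end{lemma}
{\bf Proof.} As before, $C$ does not depend on $v$, the number $\eta$ is small, and $U$ is chosen after $v$. If $h=0$ then $\Delta_0=0$. If $h\neq0$, then $\Delta$ is constant on $[0,1/n]$, so $\Delta_0\leq C\|\Delta\|_2$. In both cases Lemma \ref{Lstab} applies without the term $\Delta_0$.

{\it Kind (I).} Let $\chi$ be a smooth function that equals $1$ near the base point $t_0$ and is supported within distance $1/(2n)$ of it. By (\ref{dot}) and polynomial approximation, choose $v$ such that $|\dot T|+\|\dot\kappa+\chi'\|_{C^1}\leq\eta$. Put $E=\eta|\eps|+C_v|\delta\beta|$. Then
$$
|\delta T|+\|\delta\kappa+\eps\chi'\|_{C^1}\leq CE.
$$
Both measures vanish on an interval that contains the support of $\chi$, so $\int\delta m\,\chi'=0$. By (\ref{stab1}), $\|\Delta\|_2\leq CE$. Lemma \ref{Lpert} then gives
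$$
\int_t^1(\tilde y_0-y_0)\,ds=-\eps\chi(t)+O(E).
$$
The minima in (\ref{g}) are attained on the supports of the two measures, where $\chi=0$. Hence $\tilde g-g=-\eps\chi+O(E)$. Since $\tilde g-g$ is nonnegative at $t_0$ and nonpositive at $\tilde t_0$, we get $|\eps|\leq CE$. For small $\eta$ this proves the lemma.

{\it Kinds (II), (III), (IV).} Choose $v$ by Lemma \ref{Ldir}, so that $|\dot T|+\|\dot\kappa\|_{H^j}\leq\eta$ and $|\dot\kappa^{(j)}(t_0)|\geq c$. Again put $E=\eta|\eps|+C_v|\delta\beta|$. Then
\begin{equation}
|\delta T|+\|\delta\kappa\|_{H^j}\leq CE,\qquad |\delta\kappa^{(j)}|\geq c|\eps|-C_v|\delta\beta|\quad\mbox{near }t_0.
\label{vj}
\end{equation}
By (\ref{stab2}), $\|\Delta\|_2\leq CE$.

We first turn this into a pointwise bound. Let $I$ and $\tilde I$ be stretches of the two minimizers that lie on the same side of $t_0$ and $\tilde t_0$ and are adjacent to these points. In the interior case of (IV), take $I=J$ and $\tilde I=\tilde J$. They overlap in an interval of length at least $1/(2n)$. We claim that
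\begin{equation}
|\Delta|+|\delta m|\leq CE\quad\mbox{on }I\cap\tilde I.
\label{point}
\end{equation}
For gaps this is clear, since $\Delta$ is affine on $I\cap\tilde I$. We use contact intervals only when $j\geq3$, and then $\|\delta\kappa\|_{C^2}\leq CE$. In that case (\ref{mAB}) and Lemma \ref{Lpert} give $|\Delta'|=|\delta m|\leq C(|\Delta|+E)$ on $I\cap\tilde I$. Since $|\Delta|\leq CE$ at some point of this interval, Gronwall's inequality proves (\ref{point}).

By (\ref{point}) and Lemma \ref{Lpert}, for $i\leq j+1$,
\begin{equation}
\tilde y_i-y_i=-\delta\kappa^{(i)}+O(E)\quad\mbox{on }J\cap\tilde J.
\label{dy}
\end{equation}
One of the points $t_0,\tilde t_0$ belongs to $J\cap\tilde J$. By symmetry we may assume that it is $\tilde t_0$. Since $\tilde y_j(\tilde t_0)=0$, (\ref{vj}) and (\ref{dy}) give
\begin{equation}
c|\eps|\leq|y_j(\tilde t_0)|+CE.
\label{last}
\end{equation}
It remains to show that $|y_j(\tilde t_0)|\leq CE$. Recall that $y_j(t_0)=0$.

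For kinds (II) and (III) it is enough to show that $|\tilde t_0-t_0|\leq CE$. This is trivial if both points are $0$. Otherwise they are atoms. Suppose that $t_0<\tilde t_0$, the other case being the same. On $(t_0,\tilde t_0)$ we have $m\geq m(t_0-)+1/n$. Also $\tm\leq m(t_0-)+CE+C|\tilde t_0-t_0|$ there, by (\ref{point}) on the left stretches. If $U$ is small, it follows that
$$
|\Delta(\tilde t_0)-\Delta(t_0)|\geq\frac{|\tilde t_0-t_0|}{2n}.
$$
Both values of $\Delta$ are $O(E)$, by (\ref{point}) on the right and on the left stretches respectively. This gives the required bound.

For kind (IV) we have $m'(t_0)=0$ on $J$. By (\ref{yk}),
$$
y_j'(t_0)=y_{j+1}(t_0)=0,\qquad |y_{j+1}'(t_0)|=|y_{j+2}(t_0)|\geq1/n.
$$
Since $\tilde y_{j+1}(\tilde t_0)=0$, (\ref{dy}) gives $|y_{j+1}(\tilde t_0)|\leq C_v(|\eps|+|\delta\beta|)$. Hence $|\tilde t_0-t_0|\leq C_v(|\eps|+|\delta\beta|)$, and
$$
|y_j(\tilde t_0)|\leq C|\tilde t_0-t_0|^2\leq E
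$$
if $U$ is small.

In all cases (\ref{last}) becomes $c|\eps|\leq C\eta|\eps|+C_v|\delta\beta|$. For small $\eta$ this proves the lemma.
\qed

{\bf Proof of Theorem \ref{Th2}.} Each class is covered by countably many neighborhoods as in Lemma \ref{Lclass}, and we may take $\beta$ to be bounded on each of them. Fix a class, one such neighborhood $U$, and its direction $v$. Given $\xi$, consider the pairs $(\eps,\beta)$ such that $(\xi+\eps v,\beta,t_0)$ belongs to the class and to $U$ for some $t_0$.

By Lemma \ref{Lclass}, these pairs lie on the graph $\eps=\theta(\beta)$ of a Lipschitz function on a bounded interval. By Banach's indicatrix theorem,
$$
\int_\Reals\#\,\theta^{-1}(\eps)\,d\eps=\int|\theta'(\beta)|\,d\beta<\infty.
$$
So for almost every $\eps$ only finitely many $\beta$ occur. By (F), this class and this neighborhood almost surely contribute finitely many points to $S$. There are countably many classes and neighborhoods, so $S$ is almost surely countable. Together with Proposition \ref{Pift}, this finishes the proof.
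\qed

\end{document}
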